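\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}

\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\calH{\mathcal{H}}
\def\calI{\mathcal{I}}
\def\calJ{\mathcal{J}}
\def\calM{\mathcal{M}}
\def\calO{\mathcal{O}}
\def\calS{\mathcal{S}}
\def\calT{\mathcal{T}}
\def\calU{\mathcal{U}}
\def\calV{\mathcal{V}}
\def\calX{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Hilb}{\textup{Hilb}}
\newcommand{\Ext}{\textup{Ext}}
\newcommand{\Hom}{\textup{Hom}}
\newcommand{\Eu}{\textup{Eu}}
\newcommand{\Ch}{\textup{CC}}
\newcommand{\Ob}{\textup{Ob}}
\newcommand{\ob}{\textup{ob}}
\newcommand{\per}{\textup{per}}
\newcommand{\codim}{\textup{codim}}
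\newcommand{\id}{\textup{id}}
\newcommand{\vir}{\textup{vir}}
\newcommand{\ad}{\textup{ad}}
\newcommand{\out}{\textup{out}}
\newcommand{\wt}{\widetilde}

\title{G\"ottsche formula for surfaces with hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend G\"ottsche's formula for the Euler characteristics of Hilbert schemes of points to complex surfaces with arbitrary isolated hypersurface singularities. When the Euler characteristics are weighted by the Behrend function, each singular point multiplies G\"ottsche's product by a theta series of its Milnor lattice, whose coefficients are read off from the period map. The formula comes from an identity between Lagrangian cycles over a versal deformation. We also show that, unlike for plane curves, these Euler characteristics are not determined by the link, with or without the weight.
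\end{abstract}

\maketitle

\section{Introduction}
Let $S$ be a smooth quasi-projective surface over $\CC$, and let $\Hilb^n(S)$ be its Hilbert scheme of $n$ points. G\"ottsche's formula \cite{Go} gives
\begin{equation}\label{Got}
\sum_{n\geq0}\chi(\Hilb^n(S))q^n=G(q)^{\chi(S)},\qquad G(q)=\prod_{k\geq1}(1-q^k)^{-1}.
\end{equation}
Its counterpart for curves is Macdonald's formula. Maulik and Yun \cite{MY}, and Migliorini and Shende \cite{MS}, extended the latter to integral curves with arbitrary planar singularities: the cohomology of the Hilbert schemes of such a curve is determined by the local system $H^1$ of the nearby smooth curves. For surfaces with du Val singularities there are formulas of Toda \cite{To}, Gyenge, N\'emethi and Szendr\H{o}i \cite{GNS}, and Nakajima \cite{Nak}. They depend on presenting the singularity as a quotient.

In this note we treat all isolated hypersurface singularities. The statement involves a weight and a theta series.

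To define the weight of $Z\in\Hilb^n(S)$, embed an analytic neighborhood of $Z$ in $\CC^3$ and put $w(Z)=(-1)^n\nu(Z)$, where $\nu$ is the Behrend function \cite{Beh} of $\Hilb^n(\CC^3)$. This is independent of the embedding and multiplicative for disjoint unions. It equals $1$ wherever $\Hilb^n(\CC^3)$ is smooth of dimension $3n$, in particular when $Z$ lies in the smooth locus of $S$.

To define the theta series, let $f\in\CC[x,y,z]$ have an isolated singularity at $0$, with Milnor number $\mu$, and write $\Omega=dx\wedge dy\wedge dz$. The space of germs
\[
H_f=\Omega^3_{\CC^3,0}\big/\big(f\,\Omega^3_{\CC^3,0}+df\wedge d\Omega^1_{\CC^3,0}\big)
\]
has dimension $\mu$. Choose polynomials $g_1=1,g_2,\dots,g_\mu$ such that the $g_i\Omega$ form a basis. Put $F=f+\sum t_ig_i$, for $t$ in a small ball $V\subset\CC^\mu$. Let $U_t$ be the zero set of $F(\cdot,t)$ in a Milnor ball, and $\Delta\subset V$ the discriminant. For $t\notin\Delta$, a class $\gamma$ in the Milnor lattice $H_2(U_t,\ZZ)$ has a period covector
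\[
\per(\gamma)=\sum_i\Big(\int_\gamma g_i\,\frac{\Omega}{dF}\Big)dt_i\in T_t^*V .
\]
Let $\Lambda_m^\circ\subset T^*V$ be the set of all $\per(\gamma)$ with $\gamma^2=-2m$, and let $\Lambda_m$ be the germ of its closure at the origin of $T^*V$. We will see that $\Lambda_m$ is analytic, and empty for $m<0$. We will also see that its normal cone along the zero section is a sum of conormal varieties:
\[
C_m:=\lim_{s\to\infty}s\cdot[\Lambda_m]=\sum_{W\subset V}c_{m,W}\,[T^*_WV],\qquad c_{m,W}\geq0 .
\]
Thus $C_m$ counts the classes of square $-2m$ whose periods tend to zero. With $\Eu_W$ the local Euler obstruction, set
\[
\Theta_f(q)=\sum_{m\geq0}q^m\sum_W(-1)^{\codim\, W}c_{m,W}\,\Eu_W(0).
\]

\begin{theorem}\label{th:main}
Let $S$ be a quasi-projective surface over $\CC$ whose singular points are isolated hypersurface singularities, with equations $f_1,\dots,f_r$ and Milnor numbers $\mu_1,\dots,\mu_r$. Then
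\begin{equation}\label{main}
\sum_{n\geq0}\chi(\Hilb^n(S),w)\,q^n=G(q)^{\chi(S)+\mu_1+\cdots+\mu_r}\prod_{i=1}^r\Theta_{f_i}(q).
\end{equation}
\end{theorem}

The exponent is the Euler characteristic that a smoothing of $S$ would have. So, as for curves, the nearby smooth fibers account for all the Hilbert schemes at once, and the Milnor lattice takes over the role of the Jacobian. The lattice may be indefinite or degenerate. Since the punctual Hilbert scheme of length $n$ depends only on $f$ modulo $\mm^n$, the theorem also computes each coefficient for a non-isolated hypersurface singularity.

We deduce \eqref{main} from an identity of characteristic cycles over $V$ (Theorem \ref{th:family}). Read from right to left, that identity constrains the periods of vanishing cycles.

\begin{cor}\label{c:per}
Let $t_j\to0$ in $V\setminus\Delta$, and let $\gamma_j\in H_2(U_{t_j},\ZZ)$ be nonzero classes with $\gamma_j^2=-2m$ and $\per(\gamma_j)\to0$. Then every limit of the functionals
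\[
g\mapsto|\per(\gamma_j)|^{-1}\int_{\gamma_j}g\,\Omega/dF
\]
on $\CC[x,y,z]$ vanishes on an ideal of colength at most $m$ which contains $f$ and its partial derivatives.
\end{cor}

For a plane curve singularity, the Euler characteristics of the punctual Hilbert schemes depend only on the link, as conjectured by Oblomkov and Shende \cite{OS} and proved by Maulik \cite{Mau}. One might therefore hope to replace the periods in \eqref{main} by topological data. This is impossible.

\begin{theorem}\label{th:jump}
For a smooth plane sextic $f$, let $\Hilb^{27}_0(f)$ be the punctual Hilbert scheme of length $27$ at the vertex of the cone $\{f=0\}\subset\CC^3$. Neither $\chi(\Hilb^{27}_0(f))$ nor $\chi(\Hilb^{27}_0(f),w)$ is independent of $f$, although the links of these cones are isotopic in $S^5$.
\end{theorem}

Theorem \ref{th:main} is weaker than its model in \cite{MY} in two respects. It concerns Euler characteristics rather than cohomology groups, and it is false without the weight (\S\ref{ss:node}). Its closest analog for curves is Shende's formula in terms of Severi strata \cite{She}.

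The idea of expressing virtual counts by Noether--Lefschetz loci is due to Maulik and Pandharipande \cite{MP}. Gholampour and Sheshmani applied it to sheaves on K3 fibrations with nodal fibers \cite{GS1}, and our computation on smooth fibers follows \cite{GS2}. Sheshmani \cite{Shes} compares Donaldson--Thomas invariants with Hodge loci for hyperplane sections of the quintic, and studies the weight $w$ at points of type $A$. Closures like $\Lambda_m$ were introduced by Schnell \cite{Sch}, who proved by Hodge theory that they are analytic for polarized variations.

\subsection{Idea of the proof}
We place the singularity on a determinantal surface $S_0\subset\PP^3$. It carries a line bundle $L$ which survives only along a submanifold $B$ of codimension $p_g(S_0)$ in the space of surfaces. Over $B$, the sheaves near $I_Z\otimes L$ form the relative Hilbert scheme. Away from $B$ they deform to sheaves with first Chern class $c_1(L)+\gamma$, where $\gamma$ is a vanishing class whose periods cancel those of $c_1(L)$. A support theorem (Proposition \ref{p:supp}) shows that the direct image of the virtual class of these sheaves is determined by the smooth fibers. We then specialize this cycle to the normal bundle of $B$ in two ways. One gives the cycles $C_m$. The other gives the characteristic cycle of the direct image of $w$.

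\section{G\"ottsche formula for families of surfaces}

\subsection{The versal family}\label{ss:versal}
Let $\calU\to V$ be a good Stein representative of the family $U_t$. For $v\in T_tV$, put $\omega_v=(\partial_vF)\,\Omega/dF$. By theorems of Brieskorn and Greuel (\cite{Br}, \cite{Gr}, \cite[Chapter 8]{Loo}), every section of the dualizing sheaf of $U_t$ can be written as
\begin{equation}\label{Bri}
\omega_v+d\alpha,
\end{equation}
where $\alpha$ is a K\"ahler $1$-form, and $v$ is unique and depends holomorphically on parameters. For $t\notin\Delta$ the $\omega_v$ make up $H^2(U_t,\CC)$, so $\per$ is injective on $H_2(U_t,\ZZ)$. Also, $\mm^{k+1}\Omega^3$ maps to zero in $H_f$ for large $k$ \cite[\S3]{Br}.

Let $\calT_t=\calO(U_t)/(F_x,F_y,F_z)$ be the Tjurina algebra. The quotient of \eqref{Bri} by $\Omega/dF$ has class $\partial_vF$ in $\calT_t$. Hence the Kodaira--Spencer map $T_tV\to\calT_t$ is onto, the family is versal, and $\calT_t^\vee\subset T_t^*V$.

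Let $\wt U_t\to U_t$ be the minimal resolution. Let $T_t^{\ad}\subset T_tV$ consist of those $v$ for which $\omega_v$ is holomorphic on $\wt U_t$. The next lemma replaces the $\delta$-regularity assumed in \cite{MY}. The strictness of the inclusion is essential.

\begin{lemma}\label{l:Severi}
Let $\Sigma\subset\Delta$ be a locally closed submanifold. For $t$ in a dense open subset of $\Sigma$, we have $T_t\Sigma\subsetneq T_t^{\ad}$.
\end{lemma}
\begin{proof}
Resolve the singularities of $\calU|_\Sigma$. Over a dense open subset of $\Sigma$, the resolution is a smooth family which resolves each fiber. Let $\varphi=(\varphi_1,\varphi_2,\varphi_3)$ be its map to $\CC^3$, and lift $v\in T_t\Sigma$ locally to a vector field $\wt v$. Differentiating $F(\varphi,t)=0$, we find on the fiber over $t$
\[
-\varphi^*\omega_v=\wt v(\varphi_1)\,d\varphi_2\wedge d\varphi_3+\wt v(\varphi_2)\,d\varphi_3\wedge d\varphi_1+\wt v(\varphi_3)\,d\varphi_1\wedge d\varphi_2 .
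\]
Thus $v\in T_t^{\ad}$.

Let $Z\neq0$ be the maximal ideal cycle on $\wt U_t$. Each $d\varphi_i\wedge d\varphi_j$ vanishes along $2Z-Z_{\textup{red}}\geq Z$. So the forms $\omega_v$ with $v\in T_t\Sigma$, and all forms $d\alpha$, are sections of $K(-Z)$, where $K$ is the canonical bundle of $\wt U_t$. By \eqref{Bri}, it remains to find a section of $K$ which does not vanish along $Z$.

Both $-Z$ and $K$ are nef on the exceptional curves. The first fact gives $H^1(K(-Z))=0$, by Grauert--Riemenschneider vanishing. The second gives $\chi(K|_Z)=\frac12(K\cdot Z-Z^2)>0$. Hence $K|_Z$ has a nonzero section, and it lifts to $\wt U_t$.
\end{proof}

\subsection{Assumptions on the family of surfaces}\label{ss:assumption}
Fix $n_0$. Throughout this section $0\leq n\leq n_0$. Let $S_0\subset\PP^3$ be a surface of degree $d\geq n_0+\mu+4$, with a line bundle $L_0$. We assume:
\begin{enumerate}
\item[(A1)] $S_0$ has exactly one singular point $o$, its germ there is isomorphic to $\{f=0\}$, and $H^0(K_{S_0})\to H_f$ is onto;
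\item[(A2)] there is an exact sequence $0\to\calO_{\PP^3}(-1)^d\to\calO_{\PP^3}^d\to L_0\to0$;
\item[(A3)] every first order deformation of the germ $(S_0,o)$ is induced by a deformation of $L_0$ as a sheaf on $\PP^3$.
\end{enumerate}
Such pairs are constructed in Proposition \ref{p:det}.

Let $A$ be a small ball around $a_0=[S_0]$ in $|\calO(d)|$, to be shrunk when needed, and let $\calS\to A$ be the universal surface. Let $N$ be the vector bundle with fibers $H^2(S_a,\calO)=H^0(K_{S_a})^\vee$, of rank $p=\binom{d-1}{3}$. We normalize the duality so that an integral class $c$ on a smooth fiber gives the functional $\omega\mapsto\int c\wedge\omega$.

We will pass between sheaves on surfaces and on threefolds as follows. Consider a flat family of sheaves on smooth threefolds, whose members are torsion-free of rank one on integral surfaces. It defines a relative Cartier divisor. The equation of that divisor kills the family where the family is cyclic, hence at all associated points, hence everywhere. So the family is the direct image of a flat family on its divisor.

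The class $\gamma_0=c_1(L_0)$ extends to $\calS$, and its image in $H^2(\calO)$ is a section $\sigma$ of $N$. Let $B$ be its zero scheme. By the exponential sequence and $H^1(\calO_{S_a})=0$, the bundle $L_0$ extends to a line bundle $L$ on $\calS_B$, and $B$ is the deformation space of the sheaf $L_0$ on $\PP^3$. From (A2) we get $\Ext^{\geq2}_{\PP^3}(L_0,L_0)=0$ and $\chi(L_0,L_0)=-2d^2$. So $B$ is smooth of dimension $2d^2+1=\dim A-p$, and $d\sigma$ identifies its normal bundle with $N|_B$.

Next choose a general quartic $Q$. Intersection with $\{Q=0\}$ gives a submersion $A\to D$ onto a space of smooth curves. Its fibers $A_\Gamma$, for $\Gamma\in D$, have dimension $p$. Let $\calX\to D$ be the family of blow-ups $X_\Gamma$ of $\PP^3$ along $\Gamma$. For $a\in A_\Gamma$, the surface $S_a$ lifts isomorphically to $X_\Gamma$, and $A_\Gamma$ is open in its linear system. The lift misses the strict transform of the quartic, which is anticanonical. Therefore $X_\Gamma$ has a volume form near $S_a$, and
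\begin{equation}\label{CY}
\calO_{S_a}(S_a)\cong K_{S_a},\qquad T^*_{A/D}\cong N .
\end{equation}

By versality there is a map $\kappa:A\to V$ with an open embedding $\kappa^*\calU\subset\calS$. The complements $S_a^{\out}=S_a\setminus U_{\kappa(a)}$ form a trivial bundle of manifolds with boundary. We may assume that $\kappa$ is submersive on $B$ and on each $A_\Gamma$. Indeed, $V$ is the product of the miniversal base with a ball. The first component of $\kappa$ is submersive on $B$ by (A3) and on $A_\Gamma$ by (A1), and the second component can be chosen generically.

Restricting global $2$-forms to $U_{\kappa(a)}$ and using \eqref{Bri}, we get a map $N^\vee\to\kappa^*TV$, which is onto by (A1). Let $\iota:\kappa^*T^*V\hookrightarrow N$ be its transpose. Define
\[
A^\dagger=\{a:\sigma(a)\in\textup{im}\,\iota\},\qquad
\lambda:A^\dagger\to T^*V,\quad \lambda(a)=\big(\kappa(a),-\iota^{-1}\sigma(a)\big).
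\]
Since $(\kappa,\sigma)$ is a submersion, $A^\dagger$ is a manifold and $\lambda$ is a submersion. The preimage of the zero section is $B$.

\subsection{Rank one sheaves}
Consider the moduli space of torsion-free rank one sheaves on the fibers of $\calS$, whose Hilbert polynomial is that of $L_0$ minus $n$. It is projective over $A$. The restriction of $c_1$ to $S_a^{\out}$ is locally constant on it. Let $M_n$ be the open and closed part where this restriction agrees with $\gamma_0$. Put $\calH=\Hilb^n(\calS/A)$. We write $\rho$ for all projections to $A$ and the maps they induce.

\begin{lemma}\label{l:central}
The map $Z\mapsto I_Z$ embeds $\calH$ as an open subspace of the moduli space of rank one sheaves. After shrinking $A$, the map $Z\mapsto I_Z\otimes L$ is an isomorphism $\calH_B\cong M_n\times_AB$.
\end{lemma}
\begin{proof}
On $S_a$ we have $\Hom(I_Z,\calO)=\CC$ and $\Ext^1(I_Z,\calO)=H^1(I_Z(d-4))^\vee=0$. So the inclusion $I_Z\subset\calO$ extends to every flat deformation of $I_Z$, uniquely up to a unit. Thus both maps are open embeddings. By properness, it remains to show that the second one is onto over $a_0$.

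Let $\varphi:\wt S_0\to S_0$ be a resolution. The module $K_{S_0}/\varphi_*K_{\wt S_0}$ is a quotient of $H_f$, so $H^0(K_{S_0})$ surjects onto it. Hence $H^1(K_{\wt S_0})=0$, and $H^1(\calO_{\wt S_0})=0$.

Let $\mathcal F\in M_n$ lie over $a_0$. Then $\mathcal F^{\vee\vee}\otimes L_0^{-1}$ is a line bundle on $S_0\setminus o$ with $c_1=0$. Extend it to $\wt S_0$. The class of the extension is that of an exceptional divisor, and since $H^1(\calO_{\wt S_0})=0$ it is the line bundle of that divisor. So $\mathcal F^{\vee\vee}\cong L_0$, and $\mathcal F\cong I_Z\otimes L_0$ with $Z$ of length $n$.
\end{proof}

Let $A^\circ\subset A$ be the locus of smooth fibers, and put $B_m^\circ=\lambda^{-1}(\Lambda_m^\circ)$.

\begin{lemma}\label{l:smooth}
After shrinking $A$, the set $B_m^\circ$ is empty for $m<0$. For $0\leq m\leq n$ it is smooth of dimension $\dim B$, or empty, and
\begin{equation}\label{Msm}
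M_n|_{A^\circ}\cong\bigsqcup_{0\leq m\leq n}\Hilb^{n-m}(\calS/B_m^\circ).
\end{equation}
The germs $\Lambda_m$ for $m\leq n$ are analytic, and $\Lambda_0$ is the zero section.
\end{lemma}
\begin{proof}
A flat family of rank one torsion-free sheaves on smooth surfaces is the product of a line bundle $L'$ and the ideal of a flat family of finite subschemes \cite[Lemma 6.13]{Ko}. It lies in $M_n$ only if $c_1(L')=\gamma_0+\gamma$, with
\[
\gamma\in H^2(S_a,S_a^{\out})=H_2(U_{\kappa(a)},\ZZ).
\]
Both $\gamma_0$ and the hyperplane class vanish on $U_{\kappa(a)}$. So if $\gamma^2=-2m$, Riemann--Roch shows that the subscheme has length $n-m$.

The bundle $L'$ exists exactly over the zero scheme of $\sigma+\iota(\per(\gamma))$. This is the preimage under $\lambda$ of the graph of $\per(\gamma)$, hence smooth of dimension $\dim B$. Distinct $\gamma$ have disjoint graphs. This proves \eqref{Msm} with the union taken over all $m\leq n$.

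By Lemma \ref{l:central}, the only point of $M_0$ over $a_0$ is $L_0$, so we may assume $M_0=B$. The case $n=0$ then shows that $m\leq0$ forces $\gamma=0$.

Finally, the closure $B_m$ of $B_m^\circ$ is the image of a union of irreducible components of $M_n$, so it is analytic. Since $\lambda$ is a submersion, $B_m=\lambda^{-1}(\Lambda_m)$ and $\Lambda_m$ is analytic.
\end{proof}

\begin{prop}\label{p:supp}
The set $\rho(M_n)\setminus A^\circ$ has dimension less than $\dim B$.
\end{prop}
\begin{proof}
Let $\mathcal F\in M_n$ lie over $a$, and suppose $t=\kappa(a)\in\Delta$. Extend the line bundle $\mathcal F^{\vee\vee}$ from the smooth locus to the minimal resolution $\wt S_a$. Its class is $\gamma_0+\gamma$ for some $\gamma\in H_2(\wt U_t,\ZZ)$, and is of type $(1,1)$. Hence
\[
\sigma(a)(\omega)+\int_\gamma\omega=0\qquad\text{for all }\omega\in H^0(K_{\wt S_a}).
\]
A form $\omega\in H^0(K_{S_a})$ with local expression $\omega_v+d\alpha$ is holomorphic on $\wt S_a$ if and only if $v\in T_t^{\ad}$, and then $\int_\gamma\omega=\int_\gamma\omega_v$. Taking $v=0$ shows that $a\in A^\dagger$. Taking any $v\in T_t^{\ad}$ shows that $\lambda(a)(v)=\int_\gamma\omega_v$.

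So, for fixed $t$, the covector $\lambda(a)$ lies in one of countably many translates of $(T_t^{\ad})^\perp$. The fibers of $\lambda$ have dimension $\dim B-\mu$. Therefore
\[
\dim\big(\rho(M_n)\cap\kappa^{-1}(t)\big)\leq\dim B-\dim T_t^{\ad}.
\]
Now let $R$ be a component of $\rho(M_n)\setminus A^\circ$. A neighborhood of a general point of $R$ submerses onto a manifold $\Sigma\subset\Delta$. For general $t\in\Sigma$, Lemma \ref{l:Severi} gives $\dim R\leq\dim\Sigma+\dim B-\dim T_t^{\ad}<\dim B$.
\end{proof}

\subsection{Virtual classes}
Both $M_n$ and $\calH$ are open in relative moduli spaces of stable sheaves on $\calX/D$. The canonical bundle is trivial near the supports. So they carry perfect obstruction theories relative to $D$, with tangent and obstruction spaces $\Ext^1_{X_\Gamma}(\mathcal F,\mathcal F)$ and $\Ext^2_{X_\Gamma}(\mathcal F,\mathcal F)$, which are symmetric on each fiber (\cite{Th}, \cite[\S4]{HT}). The class $[M_n]^{\vir}$ has dimension $\dim D=\dim B$.

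The spaces $B$, $M_n$ and $\calH$, with these theories, are algebraic over an \'etale neighborhood of $a_0$. We do intersection theory there, with rational coefficients, and restrict the resulting cycles to $A$. Let $e$ be the Euler characteristic of a smooth surface of degree $d$, and write $G(q)^e=\sum e_jq^j$.

\begin{cor}\label{c:push}
We have $\rho_*[M_n]^{\vir}=\sum_{m=0}^ne_{n-m}[B_m]$ as cycles on $\rho(M_n)$.
\end{cor}
\begin{proof}
By Proposition \ref{p:supp} we may work over $A^\circ$. There $M_n$ is smooth by \eqref{Msm}, so its virtual class is the Euler class of the obstruction bundle. Restrict this bundle to a fiber $\Hilb^j(S_a)$, with tangent bundle $T$ and universal ideal $I$. By \eqref{CY}, in $K$-theory
\[
R\Hom_{X_\Gamma}(\mathcal F,\mathcal F)=R\Hom_{S_a}(I,I)-R\Hom_{S_a}(I,I\otimes K_{S_a}).
\]
Up to trivial summands, this is $T^\vee-T$, and so the obstruction bundle has class $T^\vee$. Its Euler number is $e_j$, by \eqref{Got}.
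\end{proof}

\subsection{Obstruction cones}\label{ss:cones}
Let $Y$ be a quasi-projective scheme with a perfect obstruction theory and obstruction sheaf $\Ob$. Every vector bundle $\calV$ surjecting onto $\Ob$ contains an obstruction cone $C_\calV$ \cite[\S2]{Beh}. Given a vector bundle $N$ and a map $s:N\to\Ob$, choose $\calV$ so that $s$ lifts to $\wt s:N\to\calV$. Put
\[
K(s)=\wt s^{\,-1}(C_\calV)\subset N,\qquad [s]=\wt s^{\,!}[C_\calV]\in A_*(K(s)).
\]

Embed $Y$ in a smooth quasi-projective $P$. By Jouanolou's trick, some affine bundle over $P$ has affine total space, and pulling back along it is an isomorphism on all Chow groups. When constructing or comparing classes, we may therefore choose resolutions and lifts as if $P$ were affine.

With this convention, the virtual tangent complex has the form $[T_P|_Y\to E]$, and $C_E$ is the normal cone $C_{Y/P}$. Any other $C_\calV\times T_P$ is its preimage under a surjection $\calV\oplus T_P\to E$. So $K(s)$ and $[s]$ can be computed with $\calV=E$. They do not depend on the lift, because $C_{Y/P}$ is invariant under $T_P$. The graph of $\wt s$ embeds $K(s)$ in $N\times_YC_{Y/P}$ as the zero scheme of a section of $E$. By \cite[Proposition 14.1]{Ful}, $[s]$ is the component of the expected dimension of
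\begin{equation}\label{Segre}
c(E)\cap\textup{Segre}\big(K(s),\,N\times_YC_{Y/P}\big).
\end{equation}

If $Y'$ is a square-zero extension of an affine open subset of $Y$, with ideal $\calJ$, let $o(Y')\in\Ob\otimes\calJ$ be the obstruction to extending the inclusion to a map $Y'\to Y$. The following lemma is a variant of Siebert's theorem \cite{Sie} that a virtual class depends only on the $K$-theory class of the obstruction theory.

\begin{lemma}\label{l:Siebert}
Consider two perfect obstruction theories on $Y$, with maps $s_i:N\to\Ob_i$. Suppose that
\begin{enumerate}
\item their $K$-theory classes agree on every smooth variety mapping to $Y$;
\item for every $Y'$ and $\xi\in N\otimes\calJ$, we have $o_1(Y')=s_1(\xi)$ if and only if $o_2(Y')=s_2(\xi)$.
\end{enumerate}
Then $K(s_1)=K(s_2)$ and $[s_1]=[s_2]$.
\end{lemma}
\begin{proof}
Let $\calI$ be the ideal of $Y$ in $P$, and choose lifts $\wt s_i:N\to E_i$. The preimage of the normal sheaf $N_{Y/P}\subset E_i$ is $\textup{Spec}\,\textup{Sym}\,\calJ_i$, for a quotient $\calJ_i$ of $N^\vee$. On this preimage, $\wt s_i$ is given by a map $u_i:\calI/\calI^2\to\calJ_i$.

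Apply (2) to the extension classified by $u_i$ and to the tautological $\xi\in N\otimes\calJ_i$. We find that $\calJ_1=\calJ_2$, and that $u_1-u_2$ comes from $T_P\otimes\calJ_1$. After changing $\wt s_2$ by a map $N\to T_P$, we have $u_1=u_2$. Then $K(s_1)$ and $K(s_2)$ are the same subscheme of $N\times_YC_{Y/P}$. By (1) and resolution of singularities, $c(E_1)$ and $c(E_2)$ act in the same way on Chow groups. Now use \eqref{Segre}.
\end{proof}

\subsection{Two obstruction theories on the Hilbert scheme}\label{ss:two}
From now on $Y=\calH_B=M_n\times_AB$.

For the first theory, embed $M_n$ in $P=A\times\PP^l$, with ideal $\calI_M$. Write its relative tangent complex as $[T_{P/D}\to E]$, where $E^\vee$ surjects onto $\calI_M/\calI_M^2$. The ideal of $Y$ is generated by $\calI_M$ and $\sigma$. So $[T_P\to E\oplus N]$ is a perfect obstruction theory on $Y$. Let $s_1$ be induced by the inclusion of $N$.

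\begin{lemma}\label{l:sp}
In the Chow group of $\rho(K(s_1))\subset N|_B$, we have
\[
\rho_*[s_1]=\sum_{m=0}^ne_{n-m}\,\iota_*\kappa^*C_m .
\]
\end{lemma}
\begin{proof}
Take the deformation of $P$ to the normal cone $C_{Y/P}$, with parameter $\epsilon$. Let $\calM$ be the subscheme defined by $\epsilon^{-1}\calI_M$. It is closed in the fiber product of $M_n$ with the deformation of $A$ to $N|_B$, hence proper over the latter. Its conormal sheaf is a quotient of $E^\vee$. So intersecting its normal cone with the zero section of $E$ gives a class on $\calM$.

This construction commutes with Gysin restriction to the fibers of $\epsilon$ \cite[\S4]{Man}. For $\epsilon\neq0$ we get $M_n$ with the class $[M_n]^{\vir}$. For $\epsilon=0$ we get the zero scheme of $C_{Y/P}\to E$, which is $K(s_1)$, with the class $[s_1]$.

Thus $\rho_*[s_1]$ is the specialization to $N|_B$ of the cycle in Corollary \ref{c:push}. Since $\lambda$ is a submersion, $B_m=\lambda^{-1}(\Lambda_m)$ specializes to $\iota_*\kappa^*C_m$.
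\end{proof}

For the second theory, embed $\calH$ in $P'=A\times\PP^{l'}$, and write its relative tangent complex as $[T_{P'/D}\to E']$. Near each of its points, $\calS$ is analytically the pullback of a family over $V$. Hence
\begin{equation}\label{loc}
\text{the pair $(P',\calH)$ is locally the pullback under $\kappa$ of a pair over $V$.}
\end{equation}
Since $\kappa$ is submersive on $B$ and on each $A_\Gamma$, the cone $C_{\calH/P'}$ restricts transversally to the normal cones of $\calH_B$ and of $\calH_\Gamma:=\calH|_{A_\Gamma}$. For the same reason $T_{P'}$, $T_{P'_B}$ and $T_{P'/D}$ have the same image in $E'|_Y$. So $[T_{P'_B}\to E']$ is a perfect obstruction theory on $Y$, and its obstruction sheaf $\Ob_2$ has fibers $\Ext^2_{X_\Gamma}(I_Z,I_Z)$.

By the exponential sequence, the obstruction to extending $L$ along a square-zero extension $a$ of a map to $B$ is $-c\,a^*\sigma$, for a constant $c\neq0$. Define $s_2(\xi)=c\,\xi\cdot\id$, using the action of $H^2(S_a,\calO)$.

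\begin{prop}\label{p:compare}
We have $K(s_1)=K(s_2)$ and $[s_1]=[s_2]$.
\end{prop}
\begin{proof}
We check the hypotheses of Lemma \ref{l:Siebert}. Let $I$ be the universal ideal.

(1) Up to the same trivial summands, the two classes are
\[
-R\Hom_\calX(I\otimes L,I\otimes L)\qquad\text{and}\qquad -R\Hom_\calX(I,I).
\]
Local trivializations of $L$ identify the corresponding local $\Ext$ sheaves. These identifications glue, because a unit on $\calS$ lifts locally to $\calX$ and acts in the same way through both arguments. This remains true after any base change. On a smooth base, it gives the equality in $K$-theory.

(2) For a map $a:Y'\to A$ extending $\rho$, let $\ob_a(I)\in\Ext^2_\calS(I,I\otimes\calJ)$ be the obstruction to extending $I$ flatly to $a^*\calS$. It is the product of an Atiyah class and a Kodaira--Spencer class \cite[IV.3]{Ill}. Hence
\[
\ob_a(I\otimes L)=\ob_a(I)-c\,a^*\sigma\cdot\id .
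\]
By construction, $o_1(Y')=s_1(\xi)$ means that $Y\to M_n$ extends to $Y'$ in such a way that $\sigma$ pulls back to $\xi$. Equivalently, there is a map $a$ with
\begin{equation}\label{cond}
\ob_a(I)=c\,\xi\cdot\id\qquad\text{and}\qquad a^*\sigma=\xi .
\end{equation}
The second equation can be dropped. Indeed, by (A3), the sections of $TA|_B$ which give locally trivial deformations of $\calS_B$ surject onto $N$. Moving $a$ in such a direction does not change $\ob_a(I)$, because a finite subscheme extends along a locally trivial deformation.

On the other hand, let $i$ be the inclusion of the divisor $\calS$ in $\calX$. The triangle $I(-\calS)[1]\to Li^*i_*I\to I$ gives an exact sequence
\[
T_{A/D}\otimes\calJ=\Hom_\calS\big(I,I(\calS)\otimes\calJ\big)\to\Ext^2_\calS(I,I\otimes\calJ)\to\Ext^2_\calX(I,I\otimes\calJ).
\]
The connecting map of the triangle is the Atiyah class of $I$ relative to $\calX$. So the first arrow is the change in $\ob_a(I)$ when $a$ moves along $T_{A/D}$. The second arrow takes $\ob_a(I)$ to the obstruction for $i_*I$, which is $o_2(Y')$ for every $a$. Hence $o_2(Y')=s_2(\xi)$ if and only if some $a$ satisfies the first equation of \eqref{cond}.
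\end{proof}

\subsection{Characteristic cycles}
For a constructible function on a manifold, we normalize the characteristic cycle by $\Ch(\Eu_W)=(-1)^{\codim\,W}[T^*_W]$. We need two known results.
\begin{enumerate}
\item[(C1)] If a closed subscheme of a smooth $P$ has a symmetric obstruction theory, then $T^*P$ surjects onto its obstruction sheaf. The obstruction cone in $T^*P$ has cycle $(-1)^{\dim P}\Ch(\nu)$, where $\nu$ is the Behrend function \cite[\S4]{Beh}.
\item[(C2)] Let $\rho:P\to R$ be a map of manifolds, proper on the support of a constructible function $\phi$. Then
\[
(-1)^{\dim R}\,\Ch(\rho_*\phi)=(-1)^{\dim P}\rho_*(d\rho^*)^!\,\Ch(\phi).
\]
This holds on the image of $(d\rho^*)^{-1}|\Ch(\phi)|$ in $T^*R$, which is isotropic \cite[8.3.11, 9.4.2]{KS}.
\end{enumerate}

For a point $x$ of a surface, let $Z_x(q)=\sum\chi(\Hilb^n_x,w)q^n$ be the series of its punctual Hilbert schemes. Stratifying by supports, we get for any $S$ as in Theorem \ref{th:main}
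\begin{equation}\label{prod}
\sum_n\chi(\Hilb^n(S),w)q^n=G(q)^{\chi(S^{\textup{sm}})}\prod_{x\in S^{\textup{sing}}}Z_x(q).
\end{equation}
Define $h_n(t)=\chi(\Hilb^n(U_t),w)$ by the same formula, and put
\[
\sum\wt h_nq^n=G(q)^{e-1-\mu}\sum h_nq^n .
\]
Since $\chi(S_a^{\out})=e-1-\mu$, we have $\chi(\Hilb^n(S_a),w)=\wt h_n(\kappa(a))$. In particular, $\wt h_n$ and $h_n$ are constructible near $0$. Let $j_Q:\kappa^*T^*V\hookrightarrow T^*_{A/D}\cong N$ be the transpose of $d\kappa$.

\begin{lemma}\label{l:CC}
The set $\rho(K(s_2))$ has dimension at most $\dim B$, and $\rho_*[s_2]=j_{Q*}\kappa^*\Ch(\wt h_n)$ over $B$.
\end{lemma}
\begin{proof}
By Serre duality, the transpose of $\xi\mapsto\xi\cdot\id$ is a map
\[
\Ext^1_{X_\Gamma}(I_Z,I_Z)\to H^0(\calO_{S_a}(S_a))
\]
induced by a map of sheaves on $S_a$. Away from $Z$, it is the differential of $\rho$, up to a constant. Hence it is so everywhere. Thus, up to a constant, $s_2$ lifts to $d\rho^*:T^*_{A/D}\to\calV:=T^*_{P'/D}$. This lift is defined on all of $\calH$. Let $C_\calV$ be the relative obstruction cone of $\calH$, and consider
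\[
\Xi=\rho_*(d\rho^*)^![C_\calV]\qquad\text{on}\qquad R=\rho\big((d\rho^*)^{-1}C_\calV\big)\subset T^*_{A/D}.
\]

The map $\calH_\Gamma\to\Hilb^n(X_\Gamma)$ is smooth of relative dimension $p-n$, because $H^0(K_{S_a})\to H^0(K_{S_a}|_Z)$ is onto. So the Behrend function of $\calH_\Gamma$ is $(-1)^pw$. By (C1) and (C2), the fiber of $R$ over $\Gamma$ is isotropic, and $\Xi$ restricts to $\Ch(\wt h_n\circ\kappa|_{A_\Gamma})$. Since this holds for every $\Gamma$, we have $\Xi=j_{Q*}\kappa^*\Ch(\wt h_n)$.

By \eqref{loc}, $R$ is contained in the pullback of a countable union of isotropic submanifolds of $T^*V$. Its restriction to $B$, which is $\rho(K(s_2))$, therefore has dimension at most $\dim B$. The Gysin restriction of $\Xi$ to $B$ is $\rho_*[s_2]$.
\end{proof}

\begin{theorem}\label{th:family}
Assume (A1)--(A3). Then modulo $q^{n_0+1}$ we have an identity of cycles on $T^*V$, over a neighborhood of $0\in V$:
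\begin{equation}\label{family}
\sum_{n\geq0}\Ch(h_n)\,q^n=G(q)^{1+\mu}\sum_{m\geq0}C_m\,q^m .
\end{equation}
In particular the $C_m$ with $m\leq n_0$ are conic Lagrangian cycles.
\end{theorem}
\begin{proof}
Put $\Phi=\kappa^*\Ch(\wt h_n)|_B$. Lemma \ref{l:sp}, Proposition \ref{p:compare} and Lemma \ref{l:CC} give
\[
\sum_me_{n-m}\,\iota_*\kappa^*C_m=j_{Q*}\Phi .
\]
This is an equality of cycles, because it holds in $A_{\dim B}$ of a set of dimension at most $\dim B$. It remains to compare $j_Q$ with $\iota$.

The flow of a vector field in the kernel of the Kodaira--Spencer map preserves the singularities of $U_t$, and hence preserves $\wt h_n$. So $\Phi$ is supported in $\kappa^*\calT^\vee$. On that subspace, $\iota$ is the transpose of the map
\[
H^0(K_{S_a})\to\calT_{\kappa(a)},\qquad\omega\mapsto\omega\big/(\Omega/dF).
\]
Under \eqref{CY}, the $2$-form given by a polynomial $g$ of degree $d-4$ corresponds to adding $Qg$ to the equation of $S_a$. So on $\kappa^*\calT^\vee$ we have $j_Q=\iota\circ u_Q$, where $u_Q$ is a unit of $\kappa^*\calT$ and $u_{Q'}/u_Q=Q'/Q$. Therefore
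\begin{equation}\label{unit}
\sum_me_{n-m}\,\kappa^*C_m=u_Q\cdot\Phi .
\end{equation}

We may vary $Q$ slightly while keeping $\kappa$ fixed, and the left side does not change. So each component of $\Phi$ is stable under $1+\epsilon g/Q$, for every quartic $g$ and small $\epsilon$. The fiber of such a component over $b\in B$ is a closed cone. Its stabilizer is an algebraic subgroup of the connected group $\calT_{\kappa(b)}^\times$. The Lie algebra of the stabilizer contains $\log(1+\epsilon g/Q)$, and hence all powers of $g/Q$. These powers span $\calT_{\kappa(b)}$, since the functions $g/Q$ generate the coordinate ring of $\{Q\neq0\}$. So every component of $\Phi$ is stable under all units, and $u_Q\cdot\Phi=\Phi$.

Since $\kappa|_B$ is a submersion, \eqref{unit} becomes
\begin{equation}\label{final}
\Ch(\wt h_n)=\sum_{m=0}^ne_{n-m}\,C_m .
\end{equation}
Dividing the generating series by $G(q)^{e-1-\mu}$ gives \eqref{family}. The last assertion follows by solving \eqref{family} for $C_m$.
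\end{proof}

\section{Applications}

\subsection{Determinantal surfaces}
We first show that Theorem \ref{th:family} applies to every $f$ and every $n_0$.

\begin{prop}\label{p:det}
For every $f$ and all large $d$, there is a pair $(S_0,L_0)$ satisfying (A1)--(A3).
\end{prop}
\begin{proof}
Let $o$ be the origin of $\CC^3\subset\PP^3$. Choose $k$ such that $f$ is determined by its $k$-jet and $\mm^{k+1}\Omega^3$ maps to zero in $H_f$.

Take a general $(d-1)\times d$ matrix of linear forms. Its maximal minors generate the ideal of a smooth curve $C$, and $I_C$ is $(d-1)$-regular. For large $d$, these minors span $\calO_o/\mm^{k+1}$. This is an open condition, so one example suffices. List $d$ monomials $m_1=1,m_2,\dots,m_d$, including all those of degree at most $k$, so that each $m_j$ with $j>1$ is a variable times an earlier one. These $d-1$ relations form a matrix of linear forms, whose minors on $\CC^3$ are the $\pm m_j$.

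It follows that $o\notin C$, and that $\calI=I_C\cap\mm^{k+1}$ is $d$-regular. So $\calI(d)$ is globally generated. Let $S_0$ be defined by a general element of $H^0(I_C(d))$ with the same $k$-jet as $f$. By Bertini's theorem it is smooth away from $C\cup\{o\}$. It is also smooth along $C$, because $H^0(\calI(d))$ generates the rank two bundle $N_C^\vee(d)$. For $d-4\geq k$, this gives (A1).

The equation of $S_0$ is the determinant of our matrix with one row of linear forms added. Let $L_0$ be the cokernel of this square matrix. It is a maximal Cohen--Macaulay module of rank one, hence invertible on the smooth locus. It is invertible at $o$, where one of the minors is a unit. This gives (A2). By varying the added row, we move the equation through all of $H^0(I_C(d))$, which surjects onto the $k$-jets. This gives (A3).
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
By Proposition \ref{p:det}, Lemma \ref{l:smooth} and Theorem \ref{th:family}, the series $\Theta_f$ is well defined, and each coefficient of \eqref{family} is an identity near $0$. Pass to constructible functions and evaluate at $t=0$. Since $\chi(U_0\setminus0)=0$, we get
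\begin{equation}\label{local}
Z_0(q)=G(q)^{1+\mu}\,\Theta_f(q).
\end{equation}
In particular $\Theta_f$ does not depend on the choice of the $g_i$. Substituting \eqref{local} into \eqref{prod} gives \eqref{main}.\qed

\subsection{Examples}\label{ss:node}
At any singular point, the punctual Hilbert schemes of lengths $1$ and $2$ are a point and $\PP^2$, with $w=1$. So \eqref{local} gives
\[
\Theta_f=1-\mu q+\tbinom{\mu-1}{2}q^2+\cdots .
\]
For a node we can compute from the other side. The $k$-th multiple of the vanishing sphere has square $-2k^2$ and period $ck\sqrt t\,dt$, with $c\neq0$. So $\Lambda_{k^2}$ is the parabola $\xi^2=c^2k^2t$, and $C_{k^2}=[T_0^*V]$. Hence
\[
\Theta_f=1-q-q^4-q^9-q^{16}-\cdots .
\]
The unweighted series of \cite{To} and \cite{GNS} has the factor $\sum_{k\in\ZZ}e^{2\pi ik/3}q^{k^2}=1-q-q^4+2q^9-\cdots$ in place of $\Theta_f$. The two agree through $q^8$, and the next term shows that the weight cannot be omitted from \eqref{main}.

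\subsection{Proof of Corollary \ref{c:per}}
We may assume that $\per(\gamma_j)/|\per(\gamma_j)|$ converges to a covector $\xi$. It lies in the fiber of $C_m$ over $0$. All terms in \eqref{final} are effective, so $\xi$ lies in $\Ch(\wt h_m)$. In particular $\xi\in\calT_0^\vee$, and by \eqref{Bri} the limit functional is the composition of $\xi$ with $\CC[x,y,z]\to\calT_0$.

By (C2), there is a subscheme $Z\in\Hilb^m(S_0)$ at which $d\rho^*(j_Q\xi)$ belongs to the characteristic cycle of $w$ on $\calH_\Gamma$. The function $w$ is pulled back along the smooth map $\calH_\Gamma\to\Hilb^m(X_\Gamma)$. So $j_Q\xi$ kills the relative tangent space $H^0(K_{S_0}\otimes I_Z)$. Since $d-4\geq m+\mu$, the image of this space in $\calT_0$ is the ideal generated by $I_Z$, which has colength at most $m$.\qed

\subsection{Proof of Theorem \ref{th:jump}}
Let $R=\CC[x,y,z]$, and let $w'$ be either $1$ or $w$. Let $H$ be the scheme of homogeneous ideals of colength $27$. For $f\in\PP(R_6)$ and $\phi\in\PP(R_6^\vee)$, put
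\[
a(f)=\chi(\{I\in H:f\in I\},w'),\qquad b(\phi)=\chi(\{I\in H:\phi(I_6)=0\},w').
\]
By localization for the scaling action, $a(f)=\chi(\Hilb^{27}_0(f),w')$. We must show that $a$ is not constant on the set of smooth sextics.

Let $\mathcal R$ be the Radon transform, which integrates over the hyperplane $\{\phi(f)=0\}$ with respect to $\chi$. For fixed $I$, the $\phi$ which kill $I_6$ and $f$ form a projective space. Its Euler characteristic is $\dim R_6/I_6$ if $f\in I$, and one less otherwise. Hence $\mathcal Rb=a+\textup{const}$.

By a theorem of Ernstr\"om \cite{Ern}, $\mathcal R(\Eu_W)=\pm\Eu_{W^\vee}+\textup{const}$ for every irreducible proper subvariety $W$, where $W^\vee$ is the dual variety. Distinct subvarieties have distinct duals. Moreover, the Euler obstructions of the subvarieties meeting a given open set are linearly independent on it. So it suffices to find a proper subvariety $W$ such that $\Eu_W$ occurs in $b$ and $W^\vee$ contains a smooth sextic.

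Three cubics $g_1,g_2,g_3$ without a common zero in $\PP^2$ generate a Gorenstein ideal of colength $27$, with socle in degree $6$. It is the apolar ideal $\phi^\perp$ of a unique $\phi$. Let $W$ be the closure of the set of these $\phi$. It is irreducible of dimension $21$ in $\PP^{27}$.

Let $\phi_0$ correspond to $(x^3,y^3,z^3)$. The condition $\phi(I_6)=0$ is equivalent to $I\subset\phi^\perp$. For $\phi$ near $\phi_0$, the Hilbert function of $R/\phi^\perp$ is at least that of $R/\phi_0^\perp$ in each degree. So $b(\phi)=0$ unless the two Hilbert functions are equal. If they are equal, then $\phi^\perp$ contains three cubics close to $x^3,y^3,z^3$, and it is generated by them. In that case $\phi\in W$ and $I=\phi^\perp$. Complete intersections are smooth points of $\Hilb^{27}(\CC^3)$, of local dimension $81$, so $b(\phi)=1$. Thus $b$ is the characteristic function of $W$ near $\phi_0$, and $\Eu_W$ occurs in $b$ with coefficient one.

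Finally, differentiate the equation $\phi(g_i^2)=0$ along a family of triples of cubics. We get $\dot\phi(g_i^2)=-2\phi(g_i\dot g_i)=0$. So for a general triple, the hyperplane $g_1^2+g_2^2+g_3^2$ is tangent to $W$ at $\phi$. Since $W^\vee$ is closed, it contains the smooth sextic $x^6+y^6+z^6$.\qed

\end{document}
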